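\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\QQQ}{\mathcal Q}
\newcommand{\HHH}{\mathcal H}
\newcommand{\BBB}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
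\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Claim}[Theorem]{Claim}

\begin{document}
\title{Limit sets of Veech groups of Prym forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Un groupe de Veech qui contient un \'el\'ement hyperbolique est de premi\`ere esp\`ece pour toute forme de Prym dont la vari\'et\'e de Prym est une surface, ainsi que dans toute strate de dimension au plus six, hormis peut-\^etre $\HHH^{\rm hyp}(4)$ et ses deux copies. En particulier, le groupe de Veech de la surface d'Arnoux--Yoccoz n'est pas de type fini.
\end{abstract}
\maketitle

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
We show that a Veech group containing a hyperbolic element is of the first kind in two situations. The first covers all Prym forms with a two-dimensional Prym variety and all rank one loci defined over a quadratic field, in any genus and with any marked points. The second covers all strata of Abelian or quadratic differentials of dimension at most six, except $\HHH^{\rm hyp}(4)$ and its two copies. As an application, the Veech group of the Arnoux--Yoccoz surface, which has no parabolic element, is infinitely generated. The proof counts Galois conjugates of periods along the Teichm\"uller disc.
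\end{abstract}

\section{Introduction}

\subsection{Limit sets of Veech groups}

The Veech group $\SL(X,\omega)$ of a translation surface is a Fuchsian group, and it is never cocompact~\cite{Ve}. It is {\em of the first kind} if its limit set is the whole circle, and it is then either a lattice or infinitely generated. No closed translation surface is known whose Veech group contains a hyperbolic element and is not of the first kind (see the problem list~\cite{HMSZ}).

McMullen~\cite[Theorem 10.1]{Mc2} proved that there is no such surface in genus two. Hubert and Schmidt~\cite{HS} obtained groups of the first kind by marking a connection point on a Veech surface. Lanneau and Nguyen~\cite{LN} studied the strata of quadratic differentials of dimension five. They proved that the Prym eigenforms there are completely periodic, a result that Wright~\cite{Wr2} extended to all rank one loci. They also extended McMullen's theorem to the three strata
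$$
\QQQ(8),\qquad \QQQ(-1,2,3),\qquad \QQQ(-1^3,1,2),
$$
and this leaves out $\QQQ(-1^4,4)$ and $\QQQ(-1,1,4)$. All these results on limit sets are obtained by exhibiting a dense set of parabolic directions.

This paper extends the limit set theorem of Lanneau and Nguyen by a method that does not use parabolic elements.

\begin{MainThm}\label{thm:A}
Consider an Abelian or quadratic differential in a stratum of complex dimension at most $6$, which does not belong to one of the three isomorphic components
$$
\HHH^{\rm hyp}(4),\qquad \QQQ(-1^7,3),\qquad \QQQ^{\rm hyp}(-1^2,3^2).
$$
If its Veech group contains a hyperbolic element, then this group is of the first kind. Equivalently, the limit set has no point, has one point, or is the whole circle.
\end{MainThm}

This settles dimension five. In dimension six it includes $\HHH^{\rm odd}(4)$ and the principal stratum $\QQQ(1^4)$ of genus two, where a surface with a hyperbolic element may have a dense orbit~\cite{HLM}. The next result has no restriction on the dimension.

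\begin{MainThm}\label{thm:B}
The same conclusion holds for the following surfaces, with any finite set of marked points, and for all their ramified coverings:
\begin{enumerate}
\item Prym forms with a Prym variety of dimension two, in any stratum;
\item surfaces in an affine invariant submanifold $\mathcal M$ with $\mathrm{rank}(\mathcal M)\cdot[k(\mathcal M):\Q]\le 2$, where $k(\mathcal M)$ is the field of definition.
\end{enumerate}
\end{MainThm}

Our last result concerns the genus three surface of Arnoux and Yoccoz~\cite{AY}. Hubert and Lanneau~\cite{HL} showed that its Veech group has no parabolic element. Hubert, Lanneau and M\"oller~\cite{HLM} showed that the group is non-elementary.

\begin{MainThm}\label{thm:C}
The Veech group of the Arnoux--Yoccoz surface is of the first kind and infinitely generated. In particular there are infinitely generated Veech groups without parabolic elements.
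\end{MainThm}

To our knowledge this is the first such example among closed surfaces.

\subsection{Prym loci and factors}

A translation surface $(X,\omega)$ will always carry a finite non-empty set $\Sigma$ containing the zeros of $\omega$. Affine maps preserve $\Sigma$, and saddle connections have their endpoints in $\Sigma$. Let $\rho:H^1(X,\Sigma;\R)\to H^1(X,\R)$ be the natural map, and let $\langle\cdot,\cdot\rangle$ be the cup product. We put
$$
a=[\re\omega],\quad b=[\im\omega],\qquad \widetilde S=\R a+\R b\subset H^1(X,\Sigma;\R),\qquad S=\rho(\widetilde S).
$$

\begin{Definition}
A {\em factor} of $(X,\omega)$ is a subspace $V\subset H^1(X,\Q)$ such that $V_\R$ contains $S$ and is invariant under the Hodge star operator of $g\cdot(X,\omega)$ for every $g\in\SL(2,\R)$. We write $W=S^\perp\cap V_\R$.
\end{Definition}

If $(X,\omega)$ is the orienting double covering of a quadratic differential $(Y,q)$, with involution $\tau$, then $H^1(X,\Q)^-$ is a factor. Its dimension is twice that of the Prym variety. Table~\ref{tab} lists the loci of dimension six in which this factor has dimension six, together with $\HHH^{\rm odd}(4)$, for which we take $V=H^1(X,\Q)$. The exceptions of Theorem~\ref{thm:A} are omitted. The weight $\nu$ is defined in Section~\ref{sec:weights}.

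\begin{table}[htb]
$$
\begin{array}{l|c|c||l|c|c}
\text{Stratum}&g(Y)&\nu&\text{Stratum}&g(Y)&\nu\\ \hline
\HHH^{\rm odd}(4)& &3/5&\QQQ^{\rm nonhyp}(-1^2,3^2)&2&2/5\\
\QQQ(-1^6,1^2)&0&2/3&\QQQ(-1,1^2,3)&2&8/15\\
\QQQ(-1^5,5)&1&4/7&\QQQ(1^4)&2&2/3\\
\QQQ(-1^4,1,3)&1&8/15&\QQQ(-1,9)&3&\le 6/11\\
\QQQ(-1^3,1^3)&1&2/3&\QQQ(1,7)&3&4/9\\
\QQQ(-1^3,7)&2&4/9&\QQQ(3,5)&3&\le 4/7\\
\QQQ(-1^2,1,5)&2&\le 4/7& & &
\end{array}
$$
\caption{\label{tab}Loci of dimension six with a factor of dimension six.}
\end{table}

\begin{Definition}
We call $(X,\omega)$ {\em flux-free} if, after applying an element of $\GL^+(2,\R)$, there is a number field $K\subset\R$ such that $a,b\in H^1(X,\Sigma;K)$ and $S^\sigma\perp S$ for every embedding $\sigma:K\to\C$ other than the inclusion. Here $S^\sigma$ is spanned by the absolute classes of $\sigma\circ a$ and $\sigma\circ b$.
\end{Definition}

For quadratic $K$, the orthogonality says that $\int\omega\wedge\omega'$ and McMullen's complex flux~\cite{Mc2} both vanish. A surface whose Veech group contains a hyperbolic element is flux-free (Lemma~\ref{lm:hyp}).

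\subsection{Statements of results}

The main theorems follow from two statements in which no affine symmetry is assumed.

\begin{Theorem}\label{thm:four}
If $(X,\omega)$ is flux-free and has a factor of dimension at most $4$, then $\SL(X,\omega)$ is of the first kind.
\end{Theorem}

\begin{Theorem}\label{thm:six}
Let $(X,\omega)$ belong to $\HHH^{\rm odd}(4)$, or be the orienting double covering of a quadratic differential in Table~\ref{tab}. If $(X,\omega)$ is flux-free, then $\SL(X,\omega)$ is of the first kind.
\end{Theorem}

\begin{Corollary}\label{cor:points}
Let $(X,\omega)$ be a Veech surface with quadratic trace field $K$ and with periods in $K(i)$. The affine maps preserving a given finite set of points with coordinates in $K$ form a group of the first kind. This group is infinitely generated if one of the points is not periodic.
\end{Corollary}

\begin{Remark}
One would like to have Theorem~\ref{thm:A} for every stratum. We neither prove nor disprove this. The proof of Theorem~\ref{thm:six} requires $\nu\le 2/3$, whereas $\nu=4/5$ on $\HHH^{\rm hyp}(4)$. That component is the first case left open.
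\end{Remark}

\subsection{Outline of the paper}

If the Veech group is not of the first kind, then a half-plane of the Teichm\"uller disc embeds in moduli space. We show that such a half-plane has too many points.

\begin{enumerate}
\item In the thick part, a point of the half-plane is determined up to bounded distance by a matrix with entries in $K$. Hence few points have small Galois conjugates (Section~\ref{sec:pigeon}).

\item If $\dim V=4$, the inverse square of the Hodge norm of a class in $W$ is a positive harmonic function on the disc. We use it to build a tree of thick points which branches much faster than the conjugates grow. This proves Theorem~\ref{thm:four} (Section~\ref{sec:four}).

\item If $\dim V=6$, the number of points with conjugates at most $T$ is $O(T^3)$. The growth of the conjugates is governed by the weight $\nu$, and $3\nu<2$ gives a contradiction. The Arnoux--Yoccoz surface lies in the critical case $3\nu=2$, where we also use Fatou's theorem and the theorem of Eskin, Mirzakhani and Mohammadi (Sections~\ref{sec:weights} and~\ref{sec:six}).

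\item The main theorems are deduced in Section~\ref{sec:end}.
\end{enumerate}

The use of Galois conjugate periods goes back to Calta~\cite{Ca} and McMullen~\cite{Mc2}. Comparing exponential volume growth with polynomial counts by height is a familiar step in the proofs of the hyperbolic Ax--Lindemann theorem, for instance in~\cite{UY}. The weights $\nu$ come from the Weierstrass filtration of Yu and Zuo~\cite{YZ}, which they used to compute sums of Lyapunov exponents in the non-varying strata of Chen and M\"oller~\cite{CM}.

\section{Teichm\"uller discs and non-divergence}

The letters $C$ and $c$ denote positive constants, which may depend on the surface under consideration and may change from line to line.

\subsection{Flux-free surfaces}

The following lemma is known (see~\cite{KS}, \cite[Theorem 9.4]{Mc2} and~\cite{CS}).

\begin{Lemma}\label{lm:hyp}
If $\SL(X,\omega)$ contains a hyperbolic element, then $(X,\omega)$ is flux-free.
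\end{Lemma}

\begin{proof}
Let $\phi$ be an affine map whose derivative has eigenvalues $\lambda^{\pm1}$, with $\lambda>1$. These are simple eigenvalues of $\phi^*$ on $H^1(X,\R)$~\cite[Theorem 5.3]{Mc1}, and $\phi^*$ has finite order on $\ker\rho$. So $\widetilde S$ is the eigenspace of $\phi^*+(\phi^*)^{-1}$ for the eigenvalue $\theta=\lambda+\lambda^{-1}$, and it has a basis over $K=\Q(\theta)$. On absolute cohomology this operator is self-adjoint, and it acts on $S^\sigma$ by $\sigma(\theta)\neq\theta$. Hence $S^\sigma\perp S$.
\end{proof}

We always normalize a flux-free surface so that $a$ and $b$ are defined over $K$. By Galois conjugation the planes $S^\sigma$ are symplectic and pairwise orthogonal, and they lie in $V_\C$ for every factor $V$. Thus $2[K:\Q]\le\dim V$. If $K=\Q$ the surface is square-tiled, so its Veech group is a lattice~\cite{GJ}. {\em In the proofs of Theorems~\ref{thm:four} and~\ref{thm:six} we therefore assume $K\ne\Q$.}

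\subsection{The disc}

For $z=x+iy\in\Hy$ we set
$$
\omega_z=\re\omega+z\im\omega,\qquad g_z=y^{-1/2}\begin{pmatrix}1&x\\0&y\end{pmatrix},\qquad X_z=g_z\cdot(X,\omega).
$$
The surface $X_z$ carries the form $y^{-1/2}\omega_z$, and its complex structure depends holomorphically on $z$. All the $X_z$ have the same underlying topological surface, so their cohomology groups are identified. We have $(X_z)_w=X_{z*w}$, where $z*w=x+yw$.

Let $\ell(z)$ be the length of the shortest saddle connection of $X_z$. It is bounded above in terms of the area and the stratum. Let $\|\cdot\|_z$ be the Hodge norm of $X_z$, and let $d$ be the hyperbolic distance of curvature $-1$. From $z$ to $z'$, lengths of saddle connections and Hodge norms change by a factor at most $e^{d(z,z')/2}$.

A subset of $\Hy$ is {\em separated} if its points are at mutual distance at least $1$. The {\em shadow} of $x+iy$ is the interval $[x-y,x+y]$. Points with pairwise disjoint shadows form a separated set.

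\subsection{Non-divergence}

We use two results. By Masur~\cite{Ma} (see also~\cite{EM}), a translation surface has at most $CR^2$ saddle connections of length at most $R$, for every $R>0$. By Minsky and Weiss~\cite[Theorem 6.3]{MW}, there are $C,\alpha,r_0>0$, depending only on the stratum and the area, with the following property. If every saddle connection has length at least $r_0$ somewhere along a horocycle segment, then the proportion of the segment on which $\ell<\eps$ is at most $C\eps^\alpha$.

\begin{Lemma}\label{lm:nondiv}\hfill
\begin{itemize}
\item[(a)] For every bounded interval $I$ there is $C$ such that
$$
|\{x\in I:\ \ell(x+iy)<\eps\}|\le C\eps^2\qquad\text{for all } \eps>0,\ 0<y\le1 .
$$
\item[(b)] There are $\eps_0,c_0\in(0,1/4)$, depending only on the stratum and the area, with $c_0\ell^2\le1/4$ and with the following property. Let $z=x+iy$, let $J\subset[x-2y,x+2y]$ be an interval of length $y$, and let $0<y'\le c_0\ell(z)^2y$. Then
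$$
|\{x'\in J:\ \ell(x'+iy')\ge2\eps_0\}|\ge y/2 .
$$
\end{itemize}
\end{Lemma}

\begin{proof}
(a) We may assume $\eps\le\ell(i)/4$. If a saddle connection $\gamma$ of holonomy $(s,t)$ is shorter than $\eps$ on $X_{x+iy}$, then $|s+xt|<\eps\sqrt y$ and $|t|<\eps/\sqrt y$. It follows that $|\gamma|\le C|t|\le C\eps/\sqrt y$, and that $x$ lies in an interval of length at most $C\eps\sqrt y/|\gamma|$ determined by $\gamma$. By Masur's bound, $\sum_{|\gamma|\le R}|\gamma|^{-1}\le CR$. Summing over $\gamma$ gives (a).

(b) Replacing $X$ by $X_z$, we may assume $z=i$. For a saddle connection of holonomy $(s,t)$ we have $\max_{x'\in J}|s+x't|\ge c\,\ell(i)$, with $c$ an absolute constant. So its length is at least $c/\sqrt{c_0}$ at some point of the horocycle segment $J+iy'$. Choose $c_0$ so that this exceeds $r_0$, and choose $\eps_0$ with $C(2\eps_0)^\alpha\le1/2$.
\end{proof}

We call $z$ {\em thick} if $\ell(z)\ge\eps_0$. Note that in (b) we have $d(z,x'+iy')\le\log(y/y')+C$.

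\section{Embedded half-planes and Galois conjugates}\label{sec:pigeon}

\subsection{Types}

The Delaunay decomposition of $(X_z,\Sigma)$ is a canonical decomposition into convex polygons inscribed in circles~\cite{MS}. For thick $z$, the sides are at least $\eps_0$ and the radii are bounded. So the polygons lie in a compact family of non-degenerate polygons.

The {\em type} of $z$ is the combinatorial type of this decomposition. When an involution $\tau$ is given, its action on the cells is part of the type. There are finitely many types. We fix a model cell complex $\Delta$ for each type, and for each thick $z$ an orientation preserving identification of $X_z$ with its model, compatible with $\tau$. The thick surfaces of a given type then form a relatively compact family of surfaces marked by $\Delta$.

For $\xi\in H^1(X,\Sigma;\R)$ let $|\xi|_z$ be the maximum of $|\xi(e)|$ over the Delaunay edges $e$ of $X_z$. The following hold uniformly over thick points.
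\begin{itemize}
\item[(N1)] The quotient norm of $|\cdot|_z$ on $H^1(X,\R)$ is comparable to $\|\cdot\|_z$.
\item[(N2)] If $d(z,z')\le L$, then $|\cdot|_z$ and $|\cdot|_{z'}$ are comparable, with a constant depending on $L$.
\item[(N3)] On $\ker\rho$, the norm $|\cdot|_z$ is comparable to a norm independent of $z$.
\end{itemize}
Indeed (N1) follows from compactness. For (N2), an edge of $X_z$ has bounded length on $X_{z'}$, so it is homotopic to a path with boundedly many edges of $X_{z'}$. For (N3), $\ker\rho$ is the space of functions on $\Sigma$ modulo constants, and $|\cdot|_z$ is comparable to the oscillation.

\subsection{The tautological projection}

Define a projection of $H^1(X,\Sigma;\R)$ onto $\widetilde S$ by
\begin{equation}\label{eq:Pi}
\Pi(\xi)=\frac{\langle\rho\xi,\rho b\rangle\,a-\langle\rho\xi,\rho a\rangle\,b}{\langle\rho a,\rho b\rangle}.
\end{equation}
It depends only on the plane $\widetilde S$. For thick $z$, let $\Pi_z$ be its matrix in a fixed integral basis of the relative cohomology of the model. Computing $\Pi$ with the real and imaginary parts of the form of $X_z$ shows that the matrices $\Pi_z$ are bounded.

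\begin{Proposition}\label{prop:pigeon}
Suppose that $\SL(X,\omega)$ is not of the first kind. Then there are an interval $I$, a box $\BBB=I\times(0,y_0]\subset\Hy$ with $y_0\le1$, and a constant $C$ with the following property. In a separated set of thick points of $\BBB$, at most $C$ points have a given type and a given matrix $\Pi_z$.
\end{Proposition}

\begin{proof}
Let $z,z'$ be thick, of the same type, with $\Pi_z=\Pi_{z'}$. The two flat structures on $\Delta$ then have the same plane $\widetilde S$. So a single matrix $M$ sends the edge vectors of $X_z$ to those of $X_{z'}$, and hence sends polygons to polygons. Thus $X_{z'}=M\cdot X_z$ and $\det M=1$. The matrix $M$ is bounded, because the polygons lie in a compact non-degenerate family. Therefore $\gamma=g_{z'}^{-1}Mg_z$ belongs to $\SL(X,\omega)$. Under the right action on $\Hy=\mathrm{SO}(2)\backslash\SL(2,\R)$ we have $d(z'\gamma,z)\le R$, with $R$ independent of $z$ and $z'$.

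Take a real point outside the limit set. It has a neighborhood $U$ in $\C$ which is disjoint from its images under all elements of the Veech group other than $\pm\Id$. Choose $\BBB$ so that its $R$-neighborhood lies in $U$. If $z,z'\in\BBB$, then $z'$ and $z'\gamma$ both lie in $U$. So $\gamma=\pm\Id$ and $d(z,z')\le R$.
\end{proof}

\section{Factors of dimension four}\label{sec:four}

\subsection{A positive harmonic function}

Let $(X,\omega)$ be any surface with a factor $V$ of dimension $4$, and let $0\neq v\in W$. Complete $v$ to a symplectic basis $v,v^*$ of $W$. The line $W_z^{1,0}$ is spanned by $v^*+f(z)v$ with $f$ holomorphic, and $\|v\|_z^{-2}$ is a constant multiple of $\im f(z)$. Hence
$$
h(z)=\|v\|_z^{-2}
$$
is a positive harmonic function.

\begin{Lemma}\label{lm:mass}
For every bounded open interval $I$, we have $\liminf_{y\to0}\int_Ih(x+iy)\,dx>0$.
\end{Lemma}

\begin{proof}
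By the Herglotz representation,
$$
h(x+iy)=\kappa y+\int_\R\frac{y\,d\mu(t)}{(x-t)^2+y^2}
$$
with $\kappa\ge0$ and $\mu$ a positive measure. The lower limit is at least $\pi\mu(I)$. If $\mu(I)=0$, the formula shows that $y\,\partial_y\log h\to1$ as $y\to0$, uniformly on compact subintervals of $I$.

On the other hand, let $\eta$ be the holomorphic form on $X_z$ with $[\re\eta]=v$. Forni's variational formula~\cite[\S2]{Fo} gives
$$
|y\,\partial_y\log h|\le\Big|\int_X|\eta|^2\,\frac{\eta\,\overline{\omega_z}}{\overline\eta\,\omega_z}\Big|\Big/\int_X|\eta|^2 .
$$
The right-hand side is less than $1$, because $v\perp S$ and so $\eta$ is not a multiple of $\omega_z$. By compactness it is bounded away from $1$ on each set $\{\ell\ge\eps\}$. By Lemma~\ref{lm:nondiv}(a), for small $\eps$ this set meets every horizontal segment of height $y\le1$ above a given compact subinterval of $I$. This is a contradiction.
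\end{proof}

\begin{Lemma}\label{lm:diverge}
For every $A\ge1$ there is a set $\mathcal F\subset\Hy$, whose points have pairwise disjoint shadows contained in $(-1,1)$, such that $\ell\ge2\eps_0$ on $\mathcal F$ and
$$
\sum_{w\in\mathcal F}(1+\|v\|_w)^{-A}=\infty .
$$
\end{Lemma}

\begin{proof}
Put $\beta=2-1/A$. By Lemma~\ref{lm:nondiv}(a), the integrals $\int_{-1/2}^{1/2}\ell(x+iy)^{-\beta}dx$ are bounded for $y\le 1$. Comparing with Lemma~\ref{lm:mass}, we find points $z_n=x_n+iy_n$ with $|x_n|\le1/2$, $y_n\to0$ and
$$
h(z_n)\ge c\,\ell_n^{-\beta},\qquad\text{where }\ell_n=\ell(z_n).
$$
We may assume $x_n\to x_\infty$. Let $J_n=[x_n+y_n,x_n+2y_n]$ if $x_n\ge x_\infty$, and $J_n=[x_n-2y_n,x_n-y_n]$ otherwise. The closed $y_n/4$-neighborhoods of the $J_n$ shrink to $x_\infty$ without containing it. After extracting a subsequence, they are pairwise disjoint and lie in $(-1,1)$.

Apply Lemma~\ref{lm:nondiv}(b) to $z_n$ and $J_n$, with $y_n'=c_0\ell_n^2y_n\le y_n/4$. It gives at least $c\,\ell_n^{-2}$ points $w\in J_n+iy_n'$ with $\ell(w)\ge2\eps_0$ and with real parts at least $3y'_n$ apart. Let $\mathcal F$ consist of all these points, for all $n$. Their shadows are disjoint. Since $d(z_n,w)\le2\log(1/\ell_n)+C$, we have
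$$
\|v\|_w\le C\ell_n^{-1}\|v\|_{z_n}\le C\ell_n^{-1+\beta/2}=C\ell_n^{-1/(2A)}.
$$
As $\ell_n$ is bounded above, each $n$ contributes at least $c\,\ell_n^{-3/2}\ge c$ to the sum.
\end{proof}

\subsection{Uniform branching}

\begin{Proposition}\label{prop:branch}
For every $A\ge1$ there is $L$ with the following property. For every thick $z$ and every $0\ne v\in W$ there is a finite set $\mathcal F\subset\Hy$ such that
\begin{enumerate}
\item the shadows of the points of $\mathcal F$ are pairwise disjoint and contained in $(-1,1)$;
\item for $w\in\mathcal F$, we have $d(i,w)\le L$ and $z*w$ is thick;
\item $\displaystyle\sum_{w\in\mathcal F}\Big(1+\frac{\|v\|_{z*w}}{\|v\|_z}\Big)^{-A}\ge2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Suppose that $L=n$ fails for $(z_n,v_n)$, with $\|v_n\|_{z_n}=1$. After extraction, the $z_n$ have the same type $\Delta$, the marked surfaces $X_{z_n}$ converge to a surface $X_\infty$, and the $v_n$ converge to a unit vector $v$ in $H^1(\Delta,\R)$.

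Let $V_n\subset H^1(\Delta,\Q)$ be the image of $V$. The projection onto $V_n$ along $V_n^\perp$ has bounded denominators, since it is integrally conjugate to a fixed operator. It has Hodge norm $1$, since $V$ is invariant under the star operator. So the $V_n$ take finitely many values, and we may assume that they are equal. By continuity this subspace is a factor of $X_\infty$, and $v$ is orthogonal to the tautological plane of $X_\infty$.

Lemma~\ref{lm:diverge}, applied to $X_\infty$ and $v$, gives a finite set $\mathcal F$ which satisfies (1), on which $\ell\ge2\eps_0$, and for which the sum in (3) is at least $3$. By continuity the same set works for $(z_n,v_n)$ when $n$ is large, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:four}}

Since $K\ne\Q$, the field $K$ is quadratic and $\dim V=4$. We denote Galois conjugation by a prime. The classes $\rho a'$ and $\rho b'$ lie in $W$. Suppose that the Veech group is not of the first kind, and let $\BBB$ be given by Proposition~\ref{prop:pigeon}. For thick $z$ put
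$$
H(z)=\max(|a'|_z,|b'|_z).
$$
Let $N=\dim H^1(X,\Sigma;\R)$ and $A=2N^2+1$.

\begin{Claim}\label{cl:count}
For $T\ge1$, a separated set of thick points of $\BBB$ with $H\le T$ has at most $CT^{A-1}$ elements.
\end{Claim}

\begin{proof}
The entries of $\Pi_z$ are bounded elements of $m^{-1}\mathcal O_K$, for an integer $m$ independent of $z$. By~\eqref{eq:Pi} their conjugates are at most $CT^2$. So each entry takes $O(T^2)$ values, and Proposition~\ref{prop:pigeon} applies.
\end{proof}

By Lemma~\ref{lm:nondiv}(b) there is a thick point $z_0\in\BBB$ whose shadow lies in $I$. For $z\in\Hy$ let
$$
n(z)=\max\{\|v\|_z:\ v\in W,\ \|v\|_{z_0}=1\},
$$
and let $v_z$ realize the maximum. We build a tree of thick points with root $z_0$. The children of $z$ are the points $z*w$, $w\in\mathcal F$, given by Proposition~\ref{prop:branch} for $(z,v_z)$. The shadows of the children of $z$ are disjoint and lie in the shadow of $z$. Hence each generation is a separated subset of $\BBB$.

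Define weights on the tree by $D(z_0)=e^{L/2}$ and, for a child $z'$ of $z$,
$$
D(z')=(1+r)D(z),\qquad r=\|v_z\|_{z'}/\|v_z\|_z\ge e^{-L/2}.
$$
By Proposition~\ref{prop:branch}(3),
\begin{equation}\label{eq:tree}
\sum_{z\text{ in generation }m}D(z)^{-A}\ \ge\ 2^mD(z_0)^{-A}.
\end{equation}

\begin{Claim}\label{cl:height}
We have $H\le CD$ on the tree.
\end{Claim}

\begin{proof}
We first show $n\le D$ by induction. All the Hodge norms on $W$ have the same area form. So a unit vector orthogonal to $v_z$ for $\|\cdot\|_{z_0}$ has norm $1/n(z)\le1$ at $z$, and norm at most $e^{L/2}$ at a child $z'$. Hence
$$
n(z')\le r\,n(z)+e^{L/2}\le(1+r)D(z)=D(z').
$$

Now let $z_0,\dots,z_m$ be a branch of the tree, and let $\xi$ be $a'$ or $b'$. By (N1) there are classes $\xi_k$ with $\rho\xi_k=\rho\xi$ and $|\xi_k|_{z_k}\le C\|\rho\xi\|_{z_k}\le CD(z_k)$. The difference $\xi_k-\xi_{k-1}$ lies in $\ker\rho$. By (N2) its norm at $z_k$ is at most $CD(z_k)$, and by (N3) the same holds at $z_m$. Similarly $|\xi-\xi_0|_{z_m}\le C$. From
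$$
\xi=\xi_m-\sum_{k=1}^m(\xi_k-\xi_{k-1})+(\xi-\xi_0)
$$
we get $|\xi|_{z_m}\le C\sum_{k=0}^m D(z_k)$. This is at most $CD(z_m)$, because $D$ grows at least geometrically along the branch.
\end{proof}

By the two claims, each generation has at most $CT^{A-1}$ points with $D\le T$. Since $D\ge1$, the left-hand side of~\eqref{eq:tree} is bounded independently of $m$. This contradiction proves Theorem~\ref{thm:four}.\qed

\section{Weights of the loci of dimension six}\label{sec:weights}

In this section and the next, $(X,\omega)$ is as in Theorem~\ref{thm:six}. For $\HHH^{\rm odd}(4)$, the set $\Sigma$ is the zero of $\omega$ and $V=H^1(X,\Q)$. In the other cases, $\Sigma$ is the set of fixed points of $\tau$ and $V=H^1(X,\Q)^-$. Then $\tau$ acts trivially on $\ker\rho$, so $\rho$ is an isomorphism on anti-invariant classes. In all cases $\dim W=4$, and $S$ determines $\widetilde S$.

At a zero $p$ of order $k$, choose a coordinate $\zeta$ with $\omega_z=\zeta^kd\zeta$. It is unique up to a root of unity, and we choose it continuously, hence holomorphically, in $z$. For $1\le j\le k$ let $c_{p,j}(\eta)$ be the coefficient of $\zeta^{j-1}d\zeta$ in a holomorphic form $\eta$. This functional vanishes on $\omega_z$. Its {\em weight} is $j/(k+1)$.

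Two such functionals have a determinant $\ev_z$, which is a linear form on the line $\Lambda^2W_z^{1,0}$. They form a {\em test pair} if $\ev_i\ne0$, that is, if their common kernel in $V^{1,0}_i$ is $\C\omega$. The {\em weight} $\nu$ of the pair is the sum of the two weights. Multiplying $\omega_z$ by a constant $\kappa$ multiplies $\ev_z$ by $\kappa^{-\nu}$. Moreover, for the Hodge norm,
\begin{equation}\label{eq:ev}
\|\ev_z\|\le C\big(\ell(z)\sqrt y\big)^{-\nu}.
\end{equation}
Indeed, the disc of $|\omega_z|$-radius $r=\ell(z)\sqrt y/2$ around $p$ is embedded. Integrating $|\eta|^2$ over it gives $|c_{p,j}(\eta)|\le Cr^{-j/(k+1)}\|\eta\|_z$.

\begin{Lemma}\label{lm:weights}
The surface $(X,\omega)$ has a test pair whose weight is given in Table~\ref{tab}. In the three strata with $\nu=2/3$, the pair is $(c_{p,1},c_{r,1})$ for two distinct zeros $p,r$. There, being a test pair is an open and closed condition on the surface with its two chosen zeros.
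\end{Lemma}

\begin{proof}
In $\HHH^{\rm odd}(4)$ we have $K_X\sim4p$ and $h^0(2p)=1$~\cite{KZ}. So $(c_{p,1},c_{p,2})$ is a test pair, of weight $3/5$.

In the other cases let $g=g(Y)$. Let $p_1,\dots,p_n$ be the singularities of $q$, of orders $2m_j-1\ge-1$, so that $n=8-2g$. We use the same letter for a zero of $q$ and for the point of $X$ above it. The divisor $D=\sum m_jp_j$ has degree $g+2$, and
$$
V^{1,0}=\omega\cdot H^0(Y,D),\qquad 2K_Y\sim2D-\sum p_j .
$$
At a zero $p$ of order $2m-1$, the functional $c_{p,j}$ has weight $j/(2m+1)$, and it vanishes on $V^{1,0}$ for even $j$. The common kernel of $(c_{p,1},c_{r,1})$ is $H^0(E)$ with $E=D-p-r$. That of $(c_{p,1},c_{p,3})$ is $H^0(E)$ with $E=D-2p$. In both cases $\deg E=g$, and we need $h^0(E)=1$. Below, $p$ is a zero of maximal order, and $r,r'$ are other zeros.

\medskip
\noindent{\bf Genus 0 and 1.} The condition always holds. We take $E=D-2p$ in $\QQQ(-1^5,5)$, and $E=D-p-r$ otherwise.

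\medskip
\noindent{\bf Genus 2.} The condition is $E\not\sim K_Y$.
\begin{itemize}
\item In $\QQQ(-1^3,7)$ take $E=2p$. If $2p\sim K_Y$, the three poles form a divisor in $|3p|$. This is impossible, since $p$ is then a base point of $|3p|$.
\item In $\QQQ(-1^2,1,5)$ the choices $E=2p$ and $E=p+r$, of weights $10/21$ and $4/7$, are not both canonical.
\item In $\QQQ(-1,1^2,3)$ the choices $E=p+r$ and $E=p+r'$ are not both canonical.
\item In $\QQQ(-1^2,3^2)$ take $E=p+r$. If $E$ is canonical, so is the divisor of poles. Then $q$ is the pullback of a differential in $\QQQ(-1^7,3)$, so it lies in the hyperelliptic component~\cite{La}.
\item In $\QQQ(1^4)$ the zeros form two orbits of the hyperelliptic involution. We get a test pair exactly when $p$ and $r$ are in different orbits, and this condition is open and closed.
\end{itemize}

\noindent{\bf Genus 3.} Here $n=2$. If $D-p\sim K_Y$, then the two singularities are linearly equivalent, which is impossible. So $|D-p|$ is a pencil.
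\begin{itemize}
\item In $\QQQ(1,7)$ and $\QQQ(3,5)$, one of the two choices of $E$ works unless $p$ and $r$ are both base points of the pencil. In that case $D-2p-r$ is a hyperelliptic divisor. In $\QQQ(1,7)$ this gives $K_Y\sim4p$, hence $p\sim r$. In $\QQQ(3,5)$ it gives $K_Y\sim 2p+2r=D-p$. Both are impossible.
\item In $\QQQ(-1,9)$ we have $D-p=4p$. If $p$ is not a base point, $E=3p$ works, with weight $4/11$. Otherwise the common kernel of $(c_{p,1},c_{p,5})$ is $H^0(2p)$. It has dimension one because $4p\not\sim K_Y$, and the weight is $6/11$.\qedhere
\end{itemize}
\end{proof}

\section{Factors of dimension six}\label{sec:six}

We now prove Theorem~\ref{thm:six}. Suppose that $(X,\omega)$ is flux-free and that its Veech group is not of the first kind. Let $\BBB=I\times(0,y_0]$ be given by Proposition~\ref{prop:pigeon}. The field $K$ has degree $2$ or $3$.

Let $e^{\pm t_1},e^{\pm t_2}$, with $t_1,t_2\ge0$, be the singular values of the identity map $(W,\|\cdot\|_i)\to(W,\|\cdot\|_z)$. Set
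$$
e^{u(z)}=\cosh t_1\cosh t_2 .
$$
The function $u$ is non-negative and $1$-Lipschitz. From $i$ to $z$, norms on $\Lambda^2W$ grow by a factor at most $e^{t_1+t_2}\le4e^{u(z)}$.

\subsection{A sharp count}

\begin{Proposition}\label{prop:cube}
A separated set of thick points of $\BBB$ with $e^u\le T$ has at most $CT^3$ elements.
\end{Proposition}

\begin{proof}
Write $K=\Q(\theta)$. Let $\Theta$ be the endomorphism of $V_\C$ which acts by $\sigma(\theta)$ on each $S^\sigma$, and by $0$ on the orthogonal complement of their sum. It is rational and self-adjoint for the cup product. It has three distinct eigenvalues, each with a two-dimensional eigenspace, and $S$ is the eigenspace for $\theta$.

On $W$ we have $\Theta=\kappa\Id+\Theta_0$, where $\Theta_0$ is self-adjoint and traceless, and $\Theta_0^2=\delta\Id$ with $\delta\neq0$ real. As a representation of $\Sp(W)$, the space of self-adjoint endomorphisms of $W$ is $\Lambda^2W$. Hence $\|\Theta\|_z\le Ce^{u(z)}$.

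Fix a type, and for $z$ of this type let $\Theta_z$ be the image of $\Theta$ in the model. It determines $\Pi_z$, because $S$ determines $\widetilde S$. Identify the model of $V$ with $V$ through one of these points, and let $G=\Sp(V_\R)$ and $\Lambda=\Sp(V\cap H^1(X,\Z))$. All the $\Theta_z$ lie in the orbit $\Lambda\cdot\Theta$. By Proposition~\ref{prop:pigeon}, it suffices to bound the number of points of this orbit in
$$
E_T=\{\Theta'\in G\cdot\Theta:\ \|\Theta'\|\le CT,\ \|P(\Theta')\|\le C\},
$$
where $P(\Theta')$ is the spectral projection for the eigenvalue $\theta$.

The centralizer $Z$ of $\Theta$ in $G$ is the group of real points of a $\Q$-form of $\SL_2^3$. So $\Lambda\cap Z$ is a lattice in $Z$~\cite{BH}, and $G\cdot\Theta=G/Z$ has an invariant measure. Unfolding gives
$$
\int_{G/\Lambda}\#(g\Lambda\cdot\Theta\cap E)\,dg=c\,\vol(E)
$$
for every Borel set $E\subset G/Z$. Let $O$ be a compact neighborhood of the identity which injects into $G/\Lambda$. For $g\in O$ we have $\#(\Lambda\cdot\Theta\cap E_T)\le\#(g\Lambda\cdot\Theta\cap OE_T)$. Therefore
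$$
\#(\Lambda\cdot\Theta\cap E_T)\le C\,\vol(OE_T).
$$
The set $OE_T$ lies in a set of the same form as $E_T$, with a larger constant. So it remains to show that $\vol(E_T)\le CT^3$.

The map $P$ fibers $G/Z$ over the space $G/(\Sp(S)\times\Sp(W))$ of symplectic planes. All these groups are unimodular, so the volume is obtained by integrating the invariant measures of the fibers over the base. The image of $E_T$ lies in a compact set independent of $T$. The fiber is the $\Sp(W)$-orbit of $\Theta_0$. It is an open subset of the smooth affine quadric $\{\Theta_0^2=\delta\Id\}$ in the five-dimensional space of traceless self-adjoint endomorphisms. For the invariant measure on such a quadric, the ball of radius $CT$ has volume $O(T^{5-2})$.
\end{proof}

Put $\Phi(z)=e^{-u(z)}y^{-1/3}$, and fix a compact interval $I'$ in the interior of $I$.

\begin{Lemma}\label{lm:tail}
There is $y_1\in(0,y_0]$ such that, for all $y\le y_1$ and $M\ge1$,
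$$
|\{x\in I':\ \Phi(x+iy)>M\}|\le CM^{-3/4}.
$$
\end{Lemma}

\begin{proof}
Let $\eps=M^{-3/8}$. By Lemma~\ref{lm:nondiv}(a) we only need to bound the measure of
$$
E=\{x\in I':\ \Phi(x+iy)>M,\ \ell(x+iy)\ge\eps\}.
$$
Choose $n\ge|E|/(8y)$ points $x_k\in E$ at least $4y$ apart. Lemma~\ref{lm:nondiv}(b) gives thick points $z_k\in[x_k,x_k+y]+ic_0\eps^2y$. They are separated, and they lie in $\BBB$ if $y_1$ is small. As $u$ is $1$-Lipschitz, $e^{u(z_k)}\le C\eps^{-2}y^{-1/3}M^{-1}$. By Proposition~\ref{prop:cube}, $n\le C\eps^{-6}y^{-1}M^{-3}$. Hence $|E|\le C\eps^{-6}M^{-3}=CM^{-3/4}$.
\end{proof}

\subsection{A holomorphic function with boundary values}

The Hermitian form $(\eta,\eta')=\frac i2\int\eta\wedge\overline{\eta'}$ on $W_\C$ is independent of $z$. We normalize the Hodge norm so that it agrees with this form on $W^{1,0}_z$. Let $e_1,e_2$ be an orthonormal basis of $W_i^{1,0}$, and define a linear form on $\Lambda^2W_\C$ by $\psi_0(\eta_1\wedge\eta_2)=\det\big((\eta_j,e_k)\big)$. By the Cartan decomposition of $\Sp(W)$, the Hodge structures at $i$ and $z$ split simultaneously as sums of two planes. Computing in each plane gives
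\begin{equation}\label{eq:psi}
|\psi_0(\Omega)|=e^{u(z)}\|\Omega\|_z\quad\text{for }\Omega\in\Lambda^2W_z^{1,0},\qquad\qquad\|\psi_0\|_z\le4e^{u(z)}.
\end{equation}

Take the test pair of Lemma~\ref{lm:weights}, and define
$$
F(z)=\ev_z(\Omega)/\psi_0(\Omega),\qquad0\ne\Omega\in\Lambda^2W_z^{1,0}.
$$
This function is holomorphic on $\Hy$, and $F(i)\neq0$. By~\eqref{eq:ev} and~\eqref{eq:psi},
\begin{equation}\label{eq:F}
|F(z)|\le C\,\Phi(z)\,\ell(z)^{-\nu}\,y^{1/3-\nu/2}.
\end{equation}

\begin{Lemma}\label{lm:fatou}
There is an interval $I''\subset I'$ at almost every point of which $F$ has a finite non-zero non-tangential limit.
\end{Lemma}

\begin{proof}
Since $\nu\le2/3$, inequality~\eqref{eq:F} and Lemmas~\ref{lm:tail} and~\ref{lm:nondiv}(a) give
$$
\sup_{0<y\le y_1}\int_{I'}\log^+|F(x+iy)|\,dx<\infty .
$$
By Fubini's theorem there is an interval $I''=(x_1,x_2)\subset I'$ such that $\log^+|F|$ is integrable on the two segments $\{x_j\}\times(0,y_1)$. Consider the rectangles $R_t=I''\times(t,y_1)$. Their harmonic measures, seen from a fixed point, have densities bounded uniformly as $t\to0$. So the subharmonic function $\log^+|F|$ has a harmonic majorant on $R_0$.

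Composed with a Riemann map of $R_0$, the function $F$ therefore belongs to the Nevanlinna class. A non-zero function of this class has finite non-zero non-tangential limits almost everywhere~\cite[Theorem 2.2]{Du}. The Riemann map extends conformally across the bottom side of $R_0$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:six}, case $\nu<2/3$}

By~\eqref{eq:F} and Lemmas~\ref{lm:tail} and~\ref{lm:nondiv}(a), the function $x\mapsto F(x+iy)$ tends to $0$ in measure on $I'$ as $y\to0$. This contradicts Lemma~\ref{lm:fatou}.\qed

\subsection{Proof of Theorem~\ref{thm:six}, case $\nu=2/3$}

A {\em decoration} of a surface in our locus consists of an involution with quotient in the given stratum, and of an ordered pair of zeros defining a test pair. A surface has finitely many decorations. By Lemma~\ref{lm:weights}, decorations are carried along Teichm\"uller discs and, after extraction of a subsequence, pass to limits in the stratum.

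For a decorated surface $X'$, let $\Omega_{X'}(w)$, $w\in\Hy$, be the holomorphic section of $\Lambda^2W_w^{1,0}$ with $\ev_w(\Omega_{X'}(w))=1$. It is well defined up to a constant root of unity, and it depends continuously on $X'$. We have $\Omega_{X'_z}(w)=\kappa\,\Omega_{X'}(z*w)$, with $\kappa$ independent of $w$.

We call $X'$ {\em rigid} if there is a linear form $\psi$ on $\Lambda^2W_\C$ such that
$$
\psi(\Omega_{X'}(w))=1\quad\text{and}\quad\|\psi\|_w\,\|\Omega_{X'}(w)\|_w\le4\qquad\text{for all }w\in\Hy .
$$
Rigidity is preserved by the matrices $\pm g_z$. It is also a closed condition, because the inequality keeps the forms $\psi$ bounded along a convergent sequence of surfaces.

\begin{Claim}
There is a rigid surface.
\end{Claim}

\begin{proof}
By Lemma~\ref{lm:nondiv}(a), for small $\eps$ the set of $x\in I''$ with $\limsup_{y\to0}\ell(x+iy)\ge\eps$ has positive measure. Choose such an $x$ at which $F$ has a non-zero non-tangential limit. There are points $z_n=x+iy_n$, with $y_n\to0$, such that the decorated surfaces $X_{z_n}$ converge to some $X_\infty$.

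We have $\psi_0(\Omega_X(z))=1/F(z)$. So a suitable multiple $\psi_n$ of $\psi_0$ satisfies
$$
\psi_n(\Omega_{X_{z_n}}(w))=\frac{F(z_n)}{F(x+y_nw)}\longrightarrow1\qquad\text{for every } w\in\Hy .
$$
By~\eqref{eq:psi}, the product of the Hodge norms of $\psi_n$ and $\Omega_{X_{z_n}}(w)$ is at most $4|\psi_n(\Omega_{X_{z_n}}(w))|$. Hence the $\psi_n$ are bounded, and any limit of them shows that $X_\infty$ is rigid.
\end{proof}

\begin{Claim}
There is no rigid surface.
\end{Claim}

\begin{proof}
Let $(X',\omega')$ be rigid. By Eskin, Mirzakhani and Mohammadi~\cite[Theorem 2.1]{EMM}, the orbits of a translation surface under $\SL(2,\R)$ and under the upper triangular subgroup have the same closure. So each rotated surface $(X',e^{i\alpha}\omega')$ is rigid for some decoration. A single decoration of $X'$ then works for infinitely many $\alpha\in(0,\pi)$, and we use that decoration.

The disc of $(X',e^{i\alpha}\omega')$ is the disc of $(X',\omega')$ with another parameter. At the point corresponding to $w$, its form $\re(e^{i\alpha}\omega')+w'\im(e^{i\alpha}\omega')$ equals $(\cos\alpha-w\sin\alpha)^{-1}\omega'_w$, as one sees by pairing with $\im(e^{i\alpha}\omega')$. By the homogeneity of $\ev$, rigidity gives a linear form $\psi_\alpha$ with
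$$
\psi_\alpha(\Omega_{X'}(w))=(\cos\alpha-w\sin\alpha)^{2/3}\qquad\text{for all }w\in\Hy .
$$
The functions on the left lie in a space of dimension at most $\dim\Lambda^2W=6$. Those on the right are linearly independent, since their branch points $\cot\alpha$ are distinct. This is a contradiction.
\end{proof}

The two claims contradict each other, which completes the proof of Theorem~\ref{thm:six}.\qed

\section{Limit sets of Veech groups}\label{sec:end}

A Fuchsian group with at least two limit points contains a hyperbolic element. By Lemma~\ref{lm:hyp}, it is therefore enough to check that Theorem~\ref{thm:four} or Theorem~\ref{thm:six} applies.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
An Abelian differential in a stratum of dimension at most $6$ either has genus at most $2$ or lies in $\HHH(4)$. In the first case $H^1(X,\Q)$ is a factor of dimension at most $4$. In the second case, the only component other than $\HHH^{\rm hyp}(4)$ is $\HHH^{\rm odd}(4)$~\cite{KZ}.

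Now let $(Y,q)$ be of genus $g$ and not a square, with $n$ singularities or marked points, of which $n_{\rm odd}$ have odd order. Let $(X,\omega)$ be the orienting double covering, and let $\Sigma$ be the preimage of these $n$ points. The affine group of $X$ permutes by conjugation the finitely many affine involutions with derivative $-\Id$. So the centralizer of $\tau$ has finite index, and the Veech groups of $X$ and $Y$ have the same limit set.

The stratum has dimension $2g-2+n\le6$, and $\dim H^1(X,\Q)^-=2g-2+n_{\rm odd}$ is even. If this is at most $4$, Theorem~\ref{thm:four} applies. Otherwise all orders are odd and $n=8-2g$. The possible strata then correspond to the partitions of $g+2$ into at most $8-2g$ parts $m_j$, for $0\le g\le3$. These give the entries of Table~\ref{tab} and the excluded components, so Theorem~\ref{thm:six} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
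In case (1), $H^1(X,\Q)^-$ is a factor of dimension $4$. In case (2), the Galois conjugates of the image of the tangent space of $\mathcal M$ in absolute cohomology span a rational subspace of dimension $2\,\mathrm{rank}(\mathcal M)\,[k(\mathcal M):\Q]$~\cite[Theorem 1.5]{Wr1}. By Filip~\cite[Theorem 1.6 and its proof]{Fi}, this subspace is a Hodge substructure at every point of $\mathcal M$. So it is a factor of dimension at most $4$. The notion of factor does not depend on $\Sigma$, and a factor pulls back to a factor under a ramified covering. Theorem~\ref{thm:four} therefore applies in all cases.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:points}]
The surface is flux-free over $K$, and it remains so when the points are added to $\Sigma$. The rational subspace underlying $S\oplus S'$ is a factor~\cite{Mo}. So the group is of the first kind by Theorem~\ref{thm:four}. If one of the points has an infinite orbit, the group has infinite index in a lattice. It is then not a lattice, hence not finitely generated.
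\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The Arnoux--Yoccoz surface is the orienting double covering of a differential in $\QQQ(-1^6,1^2)$~\cite{HLM}, and it carries an affine pseudo-Anosov map. By Theorem~\ref{thm:A} its Veech group is of the first kind. If the group were finitely generated, it would be a lattice. Not being cocompact, it would then contain a parabolic element, which is excluded by~\cite{HL}.
\end{proof}

\end{document}
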